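\documentclass[oneside]{amsart}
\usepackage{amssymb,esint,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\e}{\hat{\mathbf{e}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Sharp rates for the steady and unsteady cooling of an internally heated disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
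We determine how well an incompressible flow of mean enstrophy $\Pe^2$ can cool an internally heated disc. Tobasco placed the least mean-square temperature gradient between $\Pe^{-2/3}$ and $\Pe^{-2/3}\log^{4/3}\Pe$, and conjectured that the logarithm is necessary. We show that each rate is sharp for its own class of flows. Smooth time-periodic flows attain $\Pe^{-2/3}$, so the conjecture is false as posed. Among steady flows the optimal rate is exactly $\Pe^{-2/3}\log^{4/3}\Pe$. Both statements hold for every square-integrable source with positive mean, with or without slip at the wall. The same dichotomy holds for transport across a planar fluid layer. There it proves a conjecture of Kumar and gives $\Nus\lesssim\Ra^{1/2}/\log^2\Ra$ for steady no-slip Rayleigh--B\'enard convection. We also establish the conjectured rate $\Pe^{-1}$ for energy-constrained cooling.
\end{abstract}

\maketitle

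\section{Introduction}

Heat released inside a closed vessel of fluid can escape only by conduction through the wall. Stirring helps by bringing warm fluid to where it can be cooled, but stirring takes power. How much cooling can a given power buy, and is anything gained by varying the flow in time?

Such questions have been studied most for a layer between a hot and a cold wall \cite{HCD}. Power is measured there by the mean enstrophy $\Pe^2$, and transport by the Nusselt number $\Nus$. All flows obey $\Nus\lesssim\Pe^{2/3}$, which for buoyancy-driven flows is the classical bound $\Nus\lesssim\Ra^{1/2}$ in the Rayleigh number \cite{Howard,DC}. Doering and Tobasco \cite{TD,DT} built steady planar branching flows with $\Nus\gtrsim\Pe^{2/3}/\log^{4/3}\Pe$. Kumar \cite{Kumar} removed the logarithm in three dimensions. He attributed it to a topological obstruction in the plane, conjectured that it is sharp for steady planar flows, and left unsteady flows for future study. Alben's computations \cite{Alben} are consistent with his conjecture. As far as we know, the two-dimensional gap has not been narrowed from either side, whether for the layer or for the internally heated problem that is our main subject.

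In non-dimensional form, that problem is as follows. Let $D\subset\mathbb{R}^2$ be the unit disc, let $f(\bx,t)$ be a distribution of sources and sinks, and let $\bu(\bx,t)$ be divergence-free with $\bu\cdot\hat{\mathbf n}=0$ at $\partial D$. The temperature solves
\begin{equation}\label{eq:pde}
\begin{cases}
\partial_tT+\bu\cdot\nabla T=\Delta T+f&\text{in }D,\\
T=0&\text{at }\partial D,
\end{cases}
\end{equation}
with arbitrary initial data in $L^2(D)$. Write
\[
\av{\varphi}=\limsup_{\tau\to\infty}\fint_0^\tau\fint_D\varphi\,d\bx\,dt
\qquad\text{and}\qquad f_D(t)=\fint_Df(\bx,t)\,d\bx .
\]
The optimal costs over all flows and over steady flows are
\[
\mathcal C(\Pe)=\inf_{\substack{\bu(\bx,t)\\ \av{|\nabla\bu|^2}=\Pe^2}}\av{|\nabla T|^2}
\qquad\text{and}\qquad
\mathcal C_{\rm st}(\Pe)=\inf_{\substack{\bu(\bx)\\ \av{|\nabla\bu|^2}=\Pe^2}}\av{|\nabla T|^2}.
\]
Tobasco \cite[Theorem 1.1]{Tobasco} proved that
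\[
\frac{C(f)}{\Pe^{2/3}}\le\mathcal C(\Pe)\le C'(f)\frac{\log^{4/3}\Pe}{\Pe^{2/3}}
\]
for large $\Pe$, assuming $\av f>0$, $\av{|f|^2+|\nabla f|^2+|\nabla\nabla f|^2}<\infty$, and a growth condition in time. He conjectured that the upper bound gives the true rate. Our main result closes the gap for both classes of flows.

\begin{thm}\label{thm:main}
Let $f(\bx,t)$ satisfy $\av{f^2}<\infty$ and $\av f>0$. There is a constant $c(f)$ such that, for $\Pe\ge c(f)$,
\begin{equation}\label{eq:main-unsteady}
\frac{\av f^2}{\Pe^{2/3}}\lesssim\mathcal C(\Pe)\lesssim\frac{\av{f_D^2}}{\Pe^{2/3}}+\frac{\av{f^2}}{\Pe^{3/4}}
\end{equation}
and
\begin{equation}\label{eq:main-steady}
\av f^2\,\frac{\log^{4/3}\Pe}{\Pe^{2/3}}\lesssim\mathcal C_{\rm st}(\Pe)\lesssim\av{f^2}\frac{\log^{4/3}\Pe}{\Pe^{2/3}}.
\end{equation}
The implicit constants are numerical.
\end{thm}

\begin{rem}
The new rates are the upper bound in \eqref{eq:main-unsteady} and the lower bound in \eqref{eq:main-steady}. The first disproves the conjecture of \cite{Tobasco}, and the second confirms its scaling for steady flows. The other two rates are those of \cite{Tobasco}. We prove them again to remove the extra hypotheses on $f$, and to keep the flow steady when $f$ is not.
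\end{rem}

\begin{rem}
The flows behind both upper bounds are smooth, compactly supported in $D$, and independent of $f$. The theorem therefore also holds with no-slip conditions. If the net heating $f_D$ is constant in time, then \eqref{eq:main-unsteady} gives $\mathcal C(\Pe)\sim\av f^2\Pe^{-2/3}$ for large $\Pe$, so the dependence on $f$ is sharp as well.
\end{rem}

The two new bounds rest on different ideas. A steady planar flow conserves its stream function $\psi$, so a test function that depends only on $\psi$ does not feel advection. Test functions adapted to streamlines are familiar from the study of cellular flows \cite{FP}. A function of $\psi$ alone is too costly here, because $\psi$ may change sign throughout the bulk. We use instead a truncation of
\[
\log\max\big\{|\psi|,\sqrt{Uz}\big\},\qquad U\sim\Pe^{2/3}/\log^{1/3}\Pe,
\]
where $z$ measures distance from the wall. The threshold $\sqrt{Uz}$ is the size of the stream function of the branching flows in \cite{DT,Tobasco}. Advection acts on this test function only where $|\psi|$ is below the threshold, and its effect there is bounded independently of the flow. An integration by parts controls the Dirichlet integral of the test function by the enstrophy. Fast slip along the wall calls for a further correction.

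For the unsteady upper bound we replace rolls by mixing. As a heuristic, suppose that eddies of size $z$ and speed $V$ yield an effective diffusivity $(Vz)^\beta$, and take $V=\delta^{-1}(z/\delta)^\gamma$ at distance $z\ge\delta$ from the wall. The enstrophy $\int_\delta^1V^2z^{-2}\,dz$ is $O(\delta^{-3})$ if $\gamma<1/2$. The thermal resistance $\int_\delta^1(Vz)^{-\beta}\,dz$ is $O(\delta)$ if $(1+\gamma)\beta>1$. Any $\beta>2/3$ should therefore remove the logarithm. We build such an eddy from finitely many alternating sine shears. These are a classical mixing device \cite{Pierrehumbert}, and alternating shears of decreasing wavelength are used for anomalous dissipation in \cite{DEIJ}. Our analysis compares increments along commutators of maps, in the manner of H\"ormander \cite{Hormander}. It leads to a space-time Poincar\'e inequality; see \cite{ABN} for a related approach to enhanced dissipation.

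Both arguments apply to the fluid layer. Theorem \ref{thm:layer} gives the sharp steady and unsteady rates there, which proves the strong form of Kumar's conjecture. Corollary \ref{cor:RB} deduces $\Nus\lesssim\Ra^{1/2}/\log^2\Ra$ for steady planar convection.

We also treat the energy constraint $\av{|\bu|^2}=\Pe^2$, for which the rate $\Pe^{-1}$ was predicted in \cite{MDTY}. The corresponding lower bound is posed as an open problem in \cite{IV,Tobasco}. The known lower bounds are $\Pe^{-2}$ in general \cite{Tobasco}, and $\Pe^{-2}\log^2\Pe$ for steady flows and suitably positive sources \cite{BF}. Theorem \ref{thm:energy} shows that the rate is $\Pe^{-1}$.

All of our results concern orders of magnitude. We do not prove that the rescaled costs converge as $\Pe\to\infty$, and we obtain no new bound on unsteady Rayleigh--B\'enard convection.

Section \ref{sec:lower} proves the lower bounds in Theorem \ref{thm:main}. The steady upper bound is in Section \ref{sec:steady} and the unsteady one is in Section \ref{sec:unsteady}. Sections \ref{sec:layer} and \ref{sec:energy} deal with the layer and with the energy constraint.

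\subsection{Notation and conventions}

The relation $X\lesssim Y$ means $X\le CY$ with a numerical constant $C$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The symbol $\T$ denotes a circle of fixed length at least one. This length is $2\pi$ for the disc; for the layer, constants may depend on it. We write $d$ for the distance to the boundary, $\|\cdot\|$ for the spatial $L^2$-norm, and $\nabla^\perp=(-\partial_2,\partial_1)$. In polar coordinates, $\|\cdot\|_\theta$ is the $L^2(d\theta)$-norm at fixed $r$.

Velocities and sources are square integrable on bounded time intervals, and $T$ is the weak solution in $L^\infty_{\rm loc}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1_0)$. Since $\bu\cdot\nabla T$ is integrable, the standard chain rule for parabolic equations with $L^1$ data applies (see, e.g., \cite{DP}). It allows test functions $\varphi(\bx)\gamma(T)$ with $\varphi,\gamma$ bounded and Lipschitz and $\gamma(0)=0$. Testing with truncations of $T$ gives
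\begin{equation}\label{eq:energy}
\frac12\|T(\tau)\|^2+\int_0^\tau\|\nabla T\|^2\,dt=\frac12\|T(0)\|^2+\int_0^\tau\!\!\int_DfT .
\end{equation}
Hence $\av{|\nabla T|^2}$ is independent of the initial data, and $\|T(\tau)\|=O(\sqrt\tau)$ when $\av{f^2}<\infty$.

\section{Lower bounds on enstrophy-constrained cooling}\label{sec:lower}

Each of our lower bounds comes from testing \eqref{eq:pde} with a function that rises from zero to a constant near the wall. If $0\le\xi\le1$ and $\xi=1$ on $\{d\ge h\}$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:source}
\av{f\xi}\ge\av f-\sqrt{2h\av{f^2}}\ge\frac12\av f
\qquad\text{provided}\quad h\le h_0:=\frac{\av f^2}{8\av{f^2}}.
\end{equation}
If $\xi$ is steady and vanishes at $\partial D$, the time derivative in \eqref{eq:pde} averages to zero, so
\begin{equation}\label{eq:test}
\av{f\xi}=\av{\nabla T\cdot\nabla\xi-T\,\bu\cdot\nabla\xi}.
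\end{equation}
This holds for Lipschitz $\xi$, and for all $\xi\in H^1_0(D)$ if $\bu\in H^1(D)$ is steady. A radial choice, as in \cite{Tobasco}, handles general flows.

\begin{proof}[Proof of the lower bound in \eqref{eq:main-unsteady}]
Take $\xi=\min\{1,d/\delta\}$ with $\delta=\Pe^{-2/3}\le h_0$. Both $T$ and $\bu\cdot\e_r$ vanish at $\partial D$. Poincar\'e's inequality on $\{d<\delta\}$ therefore gives $|\int_DT\bu\cdot\nabla\xi|\lesssim\delta\|\nabla T\|\|\nabla\bu\|$. By \eqref{eq:source} and \eqref{eq:test},
\[
\av f\lesssim(\delta^{-1/2}+\delta\,\Pe)\av{|\nabla T|^2}^{1/2}=2\,\Pe^{1/3}\av{|\nabla T|^2}^{1/2}.\qedhere
\]
\end{proof}

\subsection{A test function for steady flows}

We work on the collar $\Sigma=\T\times(0,\frac14)$, with coordinates $(x,z)$.

\begin{prop}\label{prop:test}
Let $U$ be sufficiently large, and put $\varepsilon=U^{-1/30}$ and $L=\log(1/\varepsilon)$. Suppose that $\psi\in H^2(\Sigma)$ vanishes at $z=0$ and that $\|\psi\|_{H^2(\Sigma)}^2\le U^3L$. Then there are $\xi\in H^1(\Sigma)$ and $\mm\in L^2(\Sigma;\mathbb R^2)$ such that
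\[
0\le\xi\le L,\qquad \xi=0\ \text{ at }z=0,\qquad \xi=L\ \text{ and }\ \mm=0\ \text{ for }z\ge\varepsilon^2,
\]
and
\[
\nabla^\perp\psi\cdot\nabla\xi=\nabla\cdot\mm,\qquad\int_\Sigma|\nabla\xi|^2+|\mm|^2\lesssim UL .
\]
\end{prop}

We shall estimate $\nabla\xi$ along horizontal and vertical lines, using the next lemma.

\begin{lem}\label{lem:line}
If $\phi\in H^2(\T)$ and $a>0$ is constant, then
\begin{equation}\label{eq:line-x}
\int_\T\frac{\phi'^2}{a^2+\phi^2}\lesssim\int_\T\frac{|\phi''|}a .
\end{equation}
If $\phi\in H^2(0,h)$ has $\phi(0)=0$, and $a$ is positive, nondecreasing and Lipschitz on $[0,h]$, then with $I=\int_0^h|\phi''|/a$,
\begin{equation}\label{eq:line-z}
\int_0^h\frac{\phi'^2}{a^2+\phi^2}\lesssim\frac{|\phi'(0)|}{a(0)}+I
\qquad\text{and}\qquad
\int_\lambda^h\frac{\phi'^2}{a^2+\phi^2}\lesssim\frac1\lambda+I\quad\text{for }0<\lambda<h.
\end{equation}
\end{lem}

\begin{proof}
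The left side of \eqref{eq:line-x} equals $-\int_\T\phi''a^{-1}\arctan(\phi/a)$, which proves that bound. For \eqref{eq:line-z}, set
\[
H(p,z)=\int_p^\infty\frac{dq}{a(z)^2+q^2}.
\]
Then $0<H\le\pi/a$, $p_+H\le1$ and $\partial_zH\le0$. Let $v=(\phi')_+$. We have
\[
\frac d{dz}\big[v\,H(\phi,z)\big]\le\pi\frac{|\phi''|}a-\frac{v^2}{a^2+\phi^2},
\qquad\text{so}\qquad
\int_s^h\frac{v^2}{a^2+\phi^2}\le\pi I+v(s)H(\phi(s),s).
\]
At $s=0$ the last term is at most $\pi|\phi'(0)|/a(0)$. At $s=\lambda$, the identity $\lambda\phi'(\lambda)=\phi(\lambda)+\int_0^\lambda z\phi''\,dz$ gives $v(\lambda)\le\phi(\lambda)_+/\lambda+a(\lambda)I$, so the last term is at most $1/\lambda+\pi I$. Now repeat the argument for $-\phi$ and add.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}]
\emph{Step 1: the basic test function.} Define
\[
a_0=\varepsilon^2\sqrt U,\qquad a(z)=\max\{a_0,\sqrt{Uz}\},\qquad\Lambda(s)=\min\{L,\log_+(s/a_0)\},
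\]
and let
\[
\xi_1=\Lambda\big(\max\{|\psi|,a(z)\}\big).
\]
This function vanishes at $z=0$ and equals $L$ for $z\ge\varepsilon^2$. Almost everywhere on $\{|\psi|>a\}$, its gradient is parallel to $\nabla\psi$ and has length at most $|\nabla\psi|/|\psi|$. Almost everywhere on $\{|\psi|\le a\}$, its gradient is $w(z)\e_z$, where $w=(2z)^{-1}\one_{\{\varepsilon^4<z<\varepsilon^2\}}$. Therefore
\begin{equation}\label{eq:grad1}
|\nabla\xi_1|^2\le\frac{2|\nabla\psi|^2}{a^2+\psi^2}+w^2,\qquad\int_\Sigma w^2\lesssim\varepsilon^{-4}\le U,
\end{equation}
and
\[
\nabla^\perp\psi\cdot\nabla\xi_1=w\,\partial_x\psi\,\one_{\{|\psi|\le a\}}=\nabla\cdot\mm_1,
\qquad \mm_1=w\max\{-a,\min\{\psi,a\}\}\,\e_x .
\]
Since $|\mm_1|\le wa$,
\begin{equation}\label{eq:m1}
\int_\Sigma|\mm_1|^2\lesssim\int_{\varepsilon^4}^{\varepsilon^2}\frac Uz\,dz\lesssim UL .
\end{equation}
Also $\int_\Sigma a^{-2}\lesssim L/U$, so the Cauchy--Schwarz inequality gives
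\begin{equation}\label{eq:hessian}
\int_\Sigma\frac{|\nabla\nabla\psi|}a\lesssim(U^3L)^{1/2}(L/U)^{1/2}=UL .
\end{equation}
If $\partial_z\psi=0$ at $z=0$, then Lemma \ref{lem:line} and \eqref{eq:grad1}--\eqref{eq:hessian} finish the proof with $\xi=\xi_1$ and $\mm=\mm_1$. The remaining steps deal with slip.

\emph{Step 2: fast and slow parts of the wall.} Choose $\lambda\in[\varepsilon^{12},2\varepsilon^{12}]$ so that the length of $\T$ is a multiple of $\lambda$. Consider the $O(1/\lambda)$ intervals $I_j=((j-1)\lambda,(j+1)\lambda)\subset\T$ and the squares $R_j=I_j\times(0,2\lambda)$. Put
\[
V_j=\fint_{R_j}\partial_z\psi\quad\text{and}\quad b_j=\|\nabla\nabla\psi\|_{L^2(R_j)},\qquad\text{so that}\quad\sum_jb_j^2\le2U^3L .
\]
The scale-invariant trace and Sobolev--Poincar\'e inequalities give $\fint_{I_j}|\partial_z\psi(x,0)-V_j|\,dx\lesssim b_j$ and $\fint_{R_j}|\partial_z\psi-V_j|^4\lesssim b_j^4$. As $\psi/z$ is the average of $\partial_z\psi$ over $(0,z)$, Hardy's inequality in $L^4$ yields
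\begin{equation}\label{eq:L4}
\fint_{R_j}\Big|\frac\psi z-V_j\Big|^4\lesssim b_j^4 .
\end{equation}
Call $j$ \emph{fast} if $|V_j|\ge Ua_0+\varepsilon^{-4}b_j$, and \emph{slow} otherwise. Let $\mathcal S$ be the union of the slow intervals $I_j$. Then
\begin{equation}\label{eq:slow}
\int_{\mathcal S}|\partial_z\psi(x,0)|\,dx\lesssim\sum_j\lambda\,(Ua_0+\varepsilon^{-4}b_j)\lesssim Ua_0+\varepsilon^{-4}(\lambda U^3L)^{1/2}\lesssim Ua_0L^{1/2}.
\end{equation}

Next let $\sigma=\sqrt U/\varepsilon$, and for fast $j$ let $E_j=R_j\cap\{\operatorname{sgn}(V_j)\,\psi<\sigma\}$. At each point of $E_j$, either $z<2\sigma/|V_j|\le2\varepsilon^{27}$ or $|\psi/z-V_j|>|V_j|/2$. By \eqref{eq:L4} and Chebyshev's inequality,
\begin{equation}\label{eq:Ej}
|E_j|\lesssim\lambda\varepsilon^{27}+\lambda^2\varepsilon^{16}\lesssim\lambda^2\varepsilon^{15}.
\end{equation}

\emph{Step 3: the correction.} Let $\{h_j\}$ be the piecewise affine partition of unity on $\T$ with $h_j(j\lambda)=1$ and $h_j=0$ off $I_j$. Set
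\[
\eta_j=h_j(x)\min\{1,(2-z/\lambda)_+\},\qquad\eta=\sum_{j\text{ fast}}\eta_j,\qquad\xi_2=L\min\{1,|\psi|/\sigma\},
\]
and define
\[
\xi=(1-\eta)\xi_1+\eta\xi_2 .
\]
This function has the required range, vanishes at $z=0$, and equals $L$ for $z\ge\varepsilon^2$. On the support of $\eta$ we have $z\le2\lambda\le\varepsilon^4$, and so $\xi_1=\Lambda(|\psi|)$ there. Hence $\xi=\xi_1+\eta\,k(\psi)$, where
\[
k(p)=L\min\{1,|p|/\sigma\}-\Lambda(|p|).
\]
Note that $|k|\le L$ and that $k(p)=0$ for $|p|\ge\sigma$. For fast $j$, let $P_j$ be the primitive of $k$ that vanishes on $\{\operatorname{sgn}(V_j)\,p\ge\sigma\}$. Then
\[
\nabla^\perp\psi\cdot\nabla\big(\eta_jk(\psi)\big)=\nabla^\perp\big[P_j(\psi)\big]\cdot\nabla\eta_j=-\nabla\cdot\big(P_j(\psi)\nabla^\perp\eta_j\big).
\]
We may thus take $\mm=\mm_1+\mm_2$ with $\mm_2=-\sum_{j\text{ fast}}P_j(\psi)\nabla^\perp\eta_j$. The $j$th term vanishes off $E_j$ and is $O(L\sigma/\lambda)$, and at most two terms overlap. By \eqref{eq:Ej},
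\[
\int_\Sigma|\mm_2|^2\lesssim\lambda^{-1}L^2\sigma^2\varepsilon^{15}\le\varepsilon L^2U\lesssim UL .
\]

\emph{Step 4: the gradient.} Write $\nabla\xi=(1-\eta)\nabla\xi_1+\eta\nabla\xi_2+(\xi_2-\xi_1)\nabla\eta$. The squared norm of the last term is $O(L^2/\lambda)$, which is $O(U)$. For the second, Lemma \ref{lem:line} with $a\equiv\sigma$ and the trace inequality give
\[
\int_\Sigma|\nabla\xi_2|^2\le2L^2\int_\Sigma\frac{|\nabla\psi|^2}{\sigma^2+\psi^2}\lesssim\frac{L^2}\sigma\|\psi\|_{H^2(\Sigma)}\le\varepsilon L^{5/2}U\lesssim UL .
\]
For the first term we use \eqref{eq:grad1}. Apply \eqref{eq:line-x} on horizontal circles, and the first bound in \eqref{eq:line-z} on vertical lines with $x\in\mathcal S$. If $x\notin\mathcal S$, then $\eta=1$ for $z\le\lambda$, and we apply the second bound in \eqref{eq:line-z}. The outcome is
\[
\int_\Sigma(1-\eta)^2\frac{|\nabla\psi|^2}{a^2+\psi^2}\lesssim\int_\Sigma\frac{|\nabla\nabla\psi|}a+\frac1{a_0}\int_{\mathcal S}|\partial_z\psi(x,0)|\,dx+\frac1\lambda\lesssim UL,
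\]
by \eqref{eq:hessian} and \eqref{eq:slow}.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:main-steady}]
Write $\bu=\nabla^\perp\psi$ with $\psi\in H^2(D)\cap H^1_0(D)$. Since $\int_D\nabla\psi=0$, Poincar\'e's inequality gives $\|\psi\|_{H^2(D)}\lesssim\Pe$. The coordinates $x=\theta$, $z=(1-r^2)/2$ identify $\{1/\sqrt2<r<1\}$ with $\Sigma$. They preserve area and orientation, and hence the Jacobian $\nabla^\perp\psi\cdot\nabla\xi$. They change Sobolev norms by bounded factors, so $\|\psi\|^2_{H^2(\Sigma)}\le C_0\Pe^2$ with $C_0$ numerical.

Define $U$ by $U^3L=C_0\Pe^2$. Then $L\sim\log\Pe$ and
\begin{equation}\label{eq:UL}
\frac LU\sim\frac{\log^{4/3}\Pe}{\Pe^{2/3}} .
\end{equation}
Take $\xi$ and $\mm$ from Proposition \ref{prop:test}, and extend $\xi$ by $L$ to the rest of $D$. Since $T(\cdot,t)\in H^1_0(D)$, we have $-\int_DT\bu\cdot\nabla\xi=\int_\Sigma\mm\cdot\nabla T$. Moreover $\xi=L$ on $\{d\ge2\varepsilon^2\}$, and $2\varepsilon^2\le h_0$ for $\Pe\ge c(f)$. Applying \eqref{eq:source} and \eqref{eq:test} to $\xi/L$ gives
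\[
L\av f\lesssim(UL)^{1/2}\av{|\nabla T|^2}^{1/2}.
\]
The claim follows from \eqref{eq:UL}.
\end{proof}

\section{Steady branching flows for enstrophy-constrained cooling}\label{sec:steady}

We now match the steady lower bound. The flows are branching rolls with the length scales found in \cite{DT,Tobasco}. Unlike \cite{Tobasco}, we put all dependence on $f$ into the test function, so the flow can be steady and $f$ need not be differentiable. First we reduce to steady sources.

\begin{lem}\label{lem:positive}
Let $\bu(\bx)$ be smooth, divergence-free and compactly supported. Suppose that for each $F\in L^2(D)$, the steady solution $T_F$ with source $F$ obeys $\|\nabla T_F\|^2\le M\|F\|^2$. Then $\av{|\nabla T|^2}\le M\av{f^2}$ for every $f(\bx,t)$.
\end{lem}

\begin{proof}
Take $T(0)=0$. Then $T(t)=\int_0^te^{s\mathcal L}f(t-s)\,ds$, where $\mathcal L=\Delta-\bu\cdot\nabla$ with Dirichlet conditions. Put $F(\bx)=\|f(\bx,\cdot)\|_{L^2(0,\tau)}$. The kernel of $e^{s\mathcal L}$ is nonnegative, so Minkowski's inequality gives
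\[
\|T(\bx,\cdot)\|_{L^2(0,\tau)}\le\int_0^\infty e^{s\mathcal L}F(\bx)\,ds=T_F(\bx).
\]
By \eqref{eq:energy}, $\int_0^\tau\|\nabla T\|^2\,dt\le\int_DFT_F=\|\nabla T_F\|^2\le M\int_0^\tau\|f\|^2\,dt$.
\end{proof}

\subsection{Branching flows}

Fix an integer $J\ge2$ and an amplitude $\mu\ge1$. Let $n=2^J$, $U=n^2$, and $n_k=2^kn$ for $0\le k\le J$. Choose smooth functions $\chi_k(r)$, compactly supported in $\{r>1/n,\ 4^{-k-2}<d<4^{-k}\}$, such that
\[
\sum_k\chi_k^2=1\ \text{ on }[2/n,1-1/U],\qquad|\chi_k^{(j)}|\lesssim(rd)^{-j}\ \text{ for }j=0,1,2 .
\]
Only consecutive $\chi_k$ overlap. Define
\begin{equation}\label{eq:rolls}
\bu=\nabla^\perp\psi,\qquad\psi=\mu Ur\sum_k\chi_k(r)\frac{\cos n_k\theta}{n_k}.
\end{equation}
The radial velocity is $u_r=\mu UW$, where $W=\sum_k\chi_k\sin n_k\theta$.

On the support of $\chi_k$ we have $n_k\sim N:=\sqrt{U/d}$ and $1/d\lesssim N$. Hence $|u_\theta|\lesssim\mu U/(dN)$ and $|\nabla\bu|\lesssim\mu UN/r$. The flow is supported in the annulus $A=\{r>1/n,\ d>1/(16U)\}$, and
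\begin{equation}\label{eq:logs}
\int_A\frac{N^2}{r^2}\,d\bx\lesssim UJ,\qquad\int_A\frac{d\bx}{d^2N^2}\lesssim\frac JU .
\end{equation}
In particular, $\av{|\nabla\bu|^2}\le C_1\mu^2U^3J$ with $C_1$ numerical.

\subsection{Upper bounds on branching flows}

\begin{prop}\label{prop:rolls}
For the flow \eqref{eq:rolls} and any $f\in L^2(D)$, the steady temperature obeys $\|\nabla T\|^2\lesssim(J/U)\|f\|^2$.
\end{prop}

\begin{proof}
Normalize $\|f\|=1$. Let $f_0$ be the projection of $f$ onto angular frequencies of size at most $n/2$, and set
\[
G(r,\theta)=\int_0^r\rho f_0(\rho,\theta)\,d\rho,\qquad\eta=\frac{2GW}{\mu Ur}\in H^1_0(D).
\]
Then $\|G\|_\theta\le r$, $\|\partial_\theta G\|_\theta\le nr$, and $\int_Df_0T=-\int_D(G/r)\,\partial_rT$. Also $\eta u_r=(G/r)(\sum_k\chi_k^2+R)$, where
\[
R=2W^2-\sum_k\chi_k^2=-\sum_k\chi_k^2\cos2n_k\theta+2\sum_k\chi_k\chi_{k+1}(\cos n_k\theta-\cos3n_k\theta).
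\]
At radius $r$, the functions $GR$ and $\partial_r(GR)$ contain only frequencies of size $\gtrsim N$. Let $H$ be the mean-zero primitive of $GR$ in $\theta$. It is compactly supported in $A$, so $\iint\partial_\theta H\,\partial_rT\,dr\,d\theta=\iint\partial_rH\,\partial_\theta T\,dr\,d\theta$. Finally, the equation gives $-\int_D\eta\,\bu\cdot\nabla T=\int_D\nabla\eta\cdot\nabla T-f\eta$. Combining these identities and writing $Z=\eta u_\theta+\partial_rH$, we obtain
\begin{equation}\label{eq:identity}
\|\nabla T\|^2=\int_DfT=\int_D(f-f_0)T+\Big(\sum_k\chi_k^2-1\Big)\frac Gr\,\partial_rT-f\eta+\nabla\eta\cdot\nabla T+Z\,\frac{\partial_\theta T}r .
\end{equation}

The first term on the right contributes at most $(2/n)\|\nabla T\|$, by Parseval's identity. The second is supported in $\{r<2/n\}\cup\{d<1/U\}$, and contributes $O(U^{-1/2}\|\nabla T\|)$ because $\|G/r\|_\theta\le1$. The third contributes $O(1/U)$. For the last two, use $\partial_rG=rf_0$ and $|\partial_rW|+|\partial_rR|\lesssim1/(rd)$ to see that on $A$,
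\[
\|\nabla\eta\|_\theta\lesssim\frac1U\Big(\|f_0\|_\theta+\frac Nr\Big),\qquad
\|Z\|_\theta\lesssim\frac1N\Big(\|f_0\|_\theta+\frac1d\Big).
\]
By \eqref{eq:logs}, $\|\nabla\eta\|^2+\|Z\|^2\lesssim J/U$. Thus $\|\nabla T\|^2\lesssim(J/U)^{1/2}\|\nabla T\|+1/U$, and the claim follows.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:main-steady}]
Take the largest $J$ with $C_1U^3J\le\Pe^2$, and then choose $\mu\ge1$ so that $\av{|\nabla\bu|^2}=\Pe^2$. This gives $J/U\sim\Pe^{-2/3}\log^{4/3}\Pe$. Apply Proposition \ref{prop:rolls} and Lemma \ref{lem:positive}.
\end{proof}

\section{Unsteady mixing flows for enstrophy-constrained cooling}\label{sec:unsteady}

This section removes the logarithm. Section \ref{ss:eddy} builds a single eddy, Section \ref{ss:flow} fills the domain with copies of it, and Section \ref{ss:bounds} estimates their cooling. If $B$ is a disc, $sB$ is the concentric disc with $s$ times its radius.

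\subsection{A single eddy}\label{ss:eddy}

Let $Q_\varrho=(-\varrho,\varrho)^2$. For $S\in L^2_{\rm loc}(\mathbb R^2)$, we measure increments of length up to $a$ in the direction $\e_i$ by
\[
\omega_i(S;a,\varrho)^2=\fint_0^a\int_{Q_\varrho\cap(Q_\varrho-h\e_i)}|S(\bp+h\e_i)-S(\bp)|^2\,d\bp\,dh .
\]
A sine shear lets us trade long increments in one direction for short increments in the other.

\begin{lem}\label{lem:shear}
Let $0<b\le a\le1$ and $\Phi(x,y)=(x+a\sin(2\pi y/b),y)$. Then
\[
\omega_1(S;a,\varrho)^2\le2\pi\big[\omega_2(S;b,\varrho+2)^2+\omega_2(S\circ\Phi^{-1};b,\varrho+2)^2\big].
\]
The same holds with the coordinates exchanged.
\end{lem}

\begin{proof}
Write $\tilde S=S\circ\Phi^{-1}$. For $\bp=(x,y)\in Q_\varrho$ and $0<h<b$, let
\[
s=a\sin(2\pi y/b)-a\sin(2\pi(y+h)/b)\qquad\text{and}\qquad\bq=\bp+s\e_1 .
\]
Then $\Phi(\bq+h\e_2)=\Phi(\bp)+h\e_2$, and so
\[
S(\bq)-S(\bp)=\big[S(\bq)-S(\bq+h\e_2)\big]+\big[\tilde S(\Phi(\bp)+h\e_2)-\tilde S(\Phi(\bp))\big].
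\]
The four points on the right lie in $Q_{\varrho+2}$. For fixed $h$, the maps $\bp\mapsto\bq$ and $\Phi$ preserve area. Hence
\[
\fint_0^b\int_{Q_\varrho}|S(\bp+s\e_1)-S(\bp)|^2\,d\bp\,dh\le2\omega_2(S;b,\varrho+2)^2+2\omega_2(\tilde S;b,\varrho+2)^2 .
\]
Fix $y$ and let $h$ be uniformly distributed on $(0,b)$. Then $s$ has an arcsine law, with density at least $1/(\pi a)$ on an interval that contains $(0,a)$ or $(-a,0)$. The integral of $|S(x+s,y)-S(x,y)|^2$ over $\{x:|x|,|x+s|<\varrho\}$ is even in $s$. The left side is therefore at least $\omega_1(S;a,\varrho)^2/\pi$.
\end{proof}

Five such trades gain a factor $K^5$, using velocity gradients of order $K$.

\begin{lem}\label{lem:eddy}
Let $B$ be the disc of unit diameter centered at the origin. For each $K\ge1$ there is a divergence-free $\bv_K\in C_c^\infty(50B\times(0,1);\mathbb R^2)$ with $|\nabla\bv_K|\lesssim K$ whose flow map $Y_t$ satisfies $Y_0=Y_1=\mathrm{id}$ and
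\begin{equation}\label{eq:eddy}
\inf_{c\in\mathbb R}\int_B|S-c|^2\lesssim\int_0^1\!\!\int_{50B}|\Theta(\cdot,t)\circ Y_t-S|^2+K^{-10}|\nabla\Theta|^2
\end{equation}
for all $S\in L^2(50B)$ and $\Theta\in L^2(0,1;H^1(50B))$.
\end{lem}

\begin{proof}
Extend $S$ by zero. Join each pair of points of the unit square $Q_{1/2}\supset B$ by a horizontal and a vertical segment. This gives
\[
\inf_c\int_B|S-c|^2\le\frac12\int_{Q_{1/2}}\int_{Q_{1/2}}|S(\bp)-S(\bq)|^2\le2\omega_1(S;1,\tfrac12)^2+2\omega_2(S;1,\tfrac12)^2 .
\]
Apply Lemma \ref{lem:shear} to every term, five times in succession, with $(a,b)=(K^{-j},K^{-j-1})$ for $j=0,\dots,4$. We get at most $64$ terms of the form $\omega_i(S\circ\Psi^{-1};K^{-5},\frac{21}2)^2$. The maps $\Psi$ belong to a family $\mathcal F$ that does not depend on $S$. Each is a composition of at most five sine shears with $a\le1$ and $a/b=K$. For any functions $\Theta_\Psi\in H^1(Q_{11})$, the triangle inequality now gives
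\begin{equation}\label{eq:family}
\inf_c\int_B|S-c|^2\lesssim\sum_{\Psi\in\mathcal F}\int_{Q_{11}}|S\circ\Psi^{-1}-\Theta_\Psi|^2+K^{-10}|\nabla\Theta_\Psi|^2 .
\end{equation}

A horizontal sine shear is the time-one map of the stream function $\frac{ab}{2\pi}\cos(2\pi y/b)$, and vertical shears are similar. Multiply these stream functions by a fixed cutoff that equals one on $Q_{16}$ and is supported in $Q_{17}\subset50B$. The resulting velocities have gradients $O(K)$. Give each $\Psi\in\mathcal F$ its own time interval of length $1/64$. In the first third of it, run the cut-off shears that make up $\Psi$, in order and with fixed smooth time profiles. Rest during the second third, and undo the motion in the last third. This defines $\bv_K$.

Backward trajectories from $Q_{11}$ under at most five shears stay in $Q_{16}$. So at any resting time $t$ for $\Psi$, we have $Y_t^{-1}=\Psi^{-1}$ on $Q_{11}$, and
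\[
\int_{Q_{11}}|S\circ\Psi^{-1}-\Theta(\cdot,t)|^2\le\int_{50B}|S-\Theta(\cdot,t)\circ Y_t|^2 .
\]
Use $\Theta_\Psi=\Theta(\cdot,t)$ in \eqref{eq:family} and average over the resting times of each $\Psi$.
\end{proof}

\subsection{Mixing flows}\label{ss:flow}

Let $\Omega$ be either $D$ or the layer $\T\times(0,1)$. Fix a boundary layer width $\delta\le1/16$ and a speed $\mu\ge1$. By Vitali's covering lemma, there are finitely many points $\bx_i$ with $d_i:=d(\bx_i)\ge\delta$ such that the discs $B_i$ with center $\bx_i$ and radius $d_i/1000$ have two properties: the $\frac1{10}B_i$ are disjoint, and the $\frac12B_i$ cover $\{d\ge\delta\}$. On $500B_i$ we have $d\sim d_i$. Comparing areas shows that each $500B_i$ meets only $O(1)$ of the discs $500B_j$.

Assign to $B_i$ a strength and a period,
\[
K_i=\rho_i^{1/8}\quad\text{and}\quad\tau_i=\mu^{-1}\delta^2\,2^{\lfloor\frac34\log_2\rho_i\rfloor},\qquad\text{where }\rho_i=d_i/\delta\ge1 .
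\]
The $i$th eddy will run during the times $A_i=t_i+[0,\alpha\tau_i]+\tau_i\mathbb Z$, where $\alpha\in(0,1)$ is a small numerical constant. We choose the offsets $t_i$ one at a time so that
\begin{equation}\label{eq:schedule}
A_i\cap A_j=\emptyset\qquad\text{whenever }i\ne j\text{ and }50B_i\cap50B_j\ne\emptyset .
\end{equation}
This is possible because for such a pair $\tau_i\sim\tau_j$ and one period divides the other. Each of the $O(1)$ neighbors already scheduled thus excludes a set of $t_i\in[0,\tau_i)$ of measure $O(\alpha\tau_i)$.

For each $t_*\in t_i+\tau_i\mathbb Z$, set
\begin{equation}\label{eq:mixing}
\bu(\bx,t)=\frac{\ell_i}{\alpha\tau_i}\,\bv_{K_i}\Big(\frac{\bx-\bx_i}{\ell_i},\frac{t-t_*}{\alpha\tau_i}\Big)\qquad\text{on }50B_i\times[t_*,t_*+\alpha\tau_i],
\end{equation}
where $\ell_i$ is the diameter of $B_i$. Set $\bu=0$ elsewhere. These space-time cylinders are disjoint by \eqref{eq:schedule}. So $\bu$ is smooth, divergence-free, time-periodic and compactly supported in $\Omega$. At every time,
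\begin{equation}\label{eq:enstrophy}
\int_\Omega|\nabla\bu|^2\lesssim\sum_id_i^2\frac{K_i^2}{\tau_i^2}\lesssim\frac{\mu^2}{\delta^4}\int_\Omega\Big(1+\frac d\delta\Big)^{-5/4}\lesssim\frac{\mu^2}{\delta^3}.
\end{equation}
We take the $t_i$ proportional to $1/\mu$, so that $\av{|\nabla\bu|^2}$ is exactly proportional to $\mu^2$.

Let $X_t:\Omega\to\Omega$ be the rescaled map $Y$ on each cylinder in \eqref{eq:mixing}, and the identity elsewhere. Since $Y_0=Y_1=\mathrm{id}$, this is a smooth family of area-preserving diffeomorphisms with $\partial_tX_t=\bu(X_t,t)$. If $X_t(\bx)\ne\bx$, then both points lie in a single disc $50B_j$. Hence
\begin{equation}\label{eq:displacement}
|X_t(\bx)-\bx|\le d(\bx)/9\qquad\text{and}\qquad X_t(50B_i)\subset200B_i .
\end{equation}

\subsection{Upper bounds on mixing flows}\label{ss:bounds}

The main estimate is a Poincar\'e inequality with a small constant, valid for solutions.

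\begin{prop}\label{prop:poincare}
Let $\bu$ be given by \eqref{eq:mixing} and let $\tau\ge\delta$. Suppose that $T\in L^2(0,\tau;H^1(\Omega))$ solves $\partial_tT+\bu\cdot\nabla T=\Delta T+f$ with $f\in L^2$, and equals a constant $T_\Gamma$ on each component $\Gamma$ of $\partial\Omega$. Then there is a function $c(t)$ such that
\[
\int_0^\tau\|T-c\|^2+\delta^{1/8}\max_\Gamma|T_\Gamma-c|^2\,dt\lesssim\delta^{9/8}\int_0^\tau\|\nabla T\|^2+\delta^{9/8}\|f\|^2\,dt .
\]
The implicit constant does not depend on $\delta$, $\mu$ or $\tau$.
\end{prop}

\begin{proof}
Let $S(\cdot,t)=T(\cdot,t)\circ X_t$ and $c_i(t)=\fint_{B_i}S$.

\emph{Step 1: one disc.} Let $I\subset[0,\tau]$ be an interval of length $2\tau_i$. We claim that
\begin{equation}\label{eq:local}
\int_I\int_{B_i}|S-c_i|^2\lesssim\delta^{9/8}d_i^{7/8}\int_I\int_{500B_i}|\nabla T|^2+\delta^{9/8}f^2 .
\end{equation}
Put $\varepsilon=10^{-3}(\tau_i/K_i)^{1/2}$, which is at most the radius of $B_i$. On $500B_i$ we have $|\nabla\bu|\lesssim K_i/\tau_i\sim\varepsilon^{-2}$. Let $T_\varepsilon=\phi_\varepsilon*T$ be a standard spatial mollification. As in \cite{DL}, on $200B_i$ it satisfies
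\[
(\partial_t+\bu\cdot\nabla)T_\varepsilon=\nabla\cdot(\phi_\varepsilon*\nabla T)+\phi_\varepsilon*f+\int\phi_\varepsilon(\bx-\by)\big(\bu(\bx)-\bu(\by)\big)\cdot\nabla T(\by)\,d\by .
\]
At almost every time, therefore,
\[
\int_{200B_i}|(\partial_t+\bu\cdot\nabla)T_\varepsilon|^2\lesssim\int_{500B_i}\varepsilon^{-2}|\nabla T|^2+f^2,
\qquad
\int_{200B_i}|T-T_\varepsilon|^2\lesssim\varepsilon^2\int_{500B_i}|\nabla T|^2 .
\]
Fix $t_0\in I$ and let $S_0=T_\varepsilon(\cdot,t_0)\circ X_{t_0}$ on $50B_i$. Integrating along the trajectories $X_t$ and using \eqref{eq:displacement}, we find
\begin{equation}\label{eq:frozen}
\int_I\int_{50B_i}|S-S_0|^2\lesssim\int_I\int_{500B_i}\Big(\varepsilon^2+\frac{\tau_i^2}{\varepsilon^2}\Big)|\nabla T|^2+\tau_i^2f^2\lesssim\int_I\int_{500B_i}K_i\tau_i|\nabla T|^2+\tau_i^2f^2 .
\end{equation}

The interval $I$ contains a complete run of the $i$th eddy. Applying the rescaled form of \eqref{eq:eddy} to $S_0$, with $\Theta=T$, gives
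\[
\tau_i\inf_c\int_{B_i}|S_0-c|^2\lesssim\int_I\int_{50B_i}|S-S_0|^2+d_i^2K_i^{-10}|\nabla T|^2 .
\]
Together with \eqref{eq:frozen}, this shows that
\[
\int_I\int_{B_i}|S-c_i|^2\lesssim\int_I\int_{500B_i}\big(K_i\tau_i+d_i^2K_i^{-10}\big)|\nabla T|^2+\tau_i^2f^2 .
\]
Each of $\tau_i$, $K_i\tau_i$ and $d_i^2K_i^{-10}=\delta^2\rho_i^{3/4}$ is at most $\delta^2\rho_i^{7/8}=\delta^{9/8}d_i^{7/8}$. As $d_i\le1$, this proves \eqref{eq:local}.

\emph{Step 2: summation.} Add one index $i$ for each component $\Gamma$ of $\partial\Omega$, with
\[
B_i=\{\bx\in\overline\Omega:\operatorname{dist}(\bx,\Gamma)<2\delta\},\qquad d_i=\delta,\qquad c_i=T_\Gamma .
\]
By \eqref{eq:displacement}, $X_t(B_i)$ lies within $3\delta$ of $\Gamma$. The usual Poincar\'e inequality then gives $\int_{B_i}|S-c_i|^2\lesssim\delta^2\|\nabla T\|^2$ for these indices. Summing over all indices, define
\[
E(t)=\sum_id_i^{-7/8}\int_{B_i}|S-c_i|^2 .
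\]
For each disc, $2\tau_i\le2\delta^{5/4}\le\tau$. So $[0,\tau]$ is a union of intervals of length $2\tau_i$, with almost every point in at most two of them. By \eqref{eq:local} and the bounded overlap of the discs $500B_i$,
\begin{equation}\label{eq:E}
\int_0^\tau E\,dt\lesssim\delta^{9/8}\int_0^\tau\|\nabla T\|^2+\delta^{9/8}\|f\|^2\,dt .
\end{equation}

\emph{Step 3: from the bulk to the wall.} Fix $t$. On each $B_i$ we have $d+\delta\sim d_i$. Since the discs $\frac12B_i$ cover $\{d\ge\delta\}$, there is a Lipschitz partition of unity $\{\chi_i\}$ on $\overline\Omega$ with $\chi_i=0$ off $B_i$ and $|\nabla\chi_i|\lesssim1/d_i$. The function $g=\sum_ic_i\chi_i$ equals $T_\Gamma$ on $\Gamma$. From $S-g=\sum_i(S-c_i)\chi_i$ and $\nabla g=\sum_i(c_i-S)\nabla\chi_i$ we get
\[
\int_\Omega|S-g|^2+(d+\delta)^{9/8}|\nabla g|^2\lesssim E .
\]
Let $c$ be the mean of $g$ over the fixed connected set $\{d>1/4\}$. By the Poincar\'e and trace inequalities, the integrals of $|g-c|^2$ over this set and over its boundary are $O(E)$. Integrating along normals and using the Cauchy--Schwarz inequality, we obtain for $0\le z\le1/4$ that
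\[
\int_{\{d=z\}}|g-c|^2\lesssim\Big(1+\int_z^{1/4}(s+\delta)^{-9/8}\,ds\Big)E\lesssim(z+\delta)^{-1/8}E .
\]
Integration in $z$ gives $\|g-c\|^2\lesssim E$, and the case $z=0$ gives $\delta^{1/8}|T_\Gamma-c|^2\lesssim E$. Since $X_t$ preserves area, $\|T-c\|^2=\|S-c\|^2\lesssim E$. The proposition now follows from \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:main-unsteady}]
Let $\delta=C_2\Pe^{-2/3}$ with $C_2$ a large numerical constant. By \eqref{eq:enstrophy} we can choose $\mu\ge1$ so that $\av{|\nabla\bu|^2}=\Pe^2$. For $\tau\ge\delta$, put
\[
\mathcal D=\int_0^\tau\|\nabla T\|^2\,dt\qquad\text{and}\qquad\mathcal H=\int_0^\tau\delta f_D^2+\delta^{9/8}\|f\|^2\,dt .
\]
We have $\int_DfT\le\|f\|\,\|T-c\|+\pi|f_D|\,|c|$. Proposition \ref{prop:poincare} with $T_\Gamma=0$ and \eqref{eq:energy} therefore give
\[
\mathcal D\lesssim\|T(0)\|^2+\mathcal H^{1/2}(\mathcal D+\mathcal H)^{1/2},\qquad\text{and so}\qquad\mathcal D\lesssim\|T(0)\|^2+\mathcal H .
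\]
Divide by $\tau$ and let $\tau\to\infty$. Since $\delta^{9/8}\sim\Pe^{-3/4}$, this completes the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Steady and unsteady transport across a fluid layer}\label{sec:layer}

Let $\Omega=\T\times(0,1)$ and $f=0$, and impose $T=1$ at $z=0$ and $T=0$ at $z=1$. The Nusselt number is $\Nus=\av{|\nabla T|^2}$, with averages now taken over $\Omega$. We consider divergence-free flows that vanish at both walls and have $\av{|\nabla\bu|^2}\le\Pe^2$. Doering and Tobasco \cite{DT} proved, for large $\Pe$, that all such flows obey $\Nus\lesssim\Pe^{2/3}$, and that some steady ones achieve $\Nus\gtrsim\Pe^{2/3}/\log^{4/3}\Pe$. Both of their bounds are sharp.

\begin{thm}\label{thm:layer}
For all sufficiently large $\Pe$,
\[
\sup_{\bu(\bx,t)}\Nus\sim\Pe^{2/3}\qquad\text{and}\qquad\sup_{\bu(\bx)}\Nus\sim\frac{\Pe^{2/3}}{\log^{4/3}\Pe}.
\]
\end{thm}

\begin{proof}
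In view of the results just quoted, we need an unsteady lower bound and a steady upper bound. For the first, use the flow \eqref{eq:mixing} with $\mu=1$ and $\delta$ a large multiple of $\Pe^{-2/3}$. For any $c$ we have $\max_\Gamma|T_\Gamma-c|\ge1/2$. Proposition \ref{prop:poincare} thus gives $1\lesssim\delta\,\Nus$.

Now let $\bu$ be steady, and let $T$ be the steady temperature. No fluid crosses the wall $z=0$, so $\bu=\nabla^\perp\psi$ for a single-valued $\psi$ that vanishes there. The no-slip condition gives $\|\psi\|^2_{H^2(\Omega)}\le C_0\Pe^2$. Apply Proposition \ref{prop:test} with $U^3L=C_0\Pe^2$, extending $\xi$ by $L$ and $\mm$ by zero. Then
\[
\int_\Omega(T-1)\,\bu\cdot\nabla T=0\qquad\text{and}\qquad\int_\Omega\xi\,\bu\cdot\nabla T=-\int_\Omega(T-1)\,\bu\cdot\nabla\xi=\int_\Omega\mm\cdot\nabla T .
\]
Testing the equation with $L(T-1)+\xi\in H^1_0(\Omega)$ yields
\[
L\|\nabla T\|^2=-\int_\Omega(\nabla\xi+\mm)\cdot\nabla T\lesssim(UL)^{1/2}\|\nabla T\| .
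\]
Hence $\Nus\lesssim U/L$, and \eqref{eq:UL} finishes the proof.
\end{proof}

It was observed in \cite{DT,Tobasco} that a logarithmic improvement of this kind would pass to buoyancy-driven convection.

\begin{cor}\label{cor:RB}
For large $\Ra$, every steady state of two-dimensional Rayleigh--B\'enard convection in $\T\times(0,1)$ with no-slip, isothermal walls obeys
\[
\Nus\lesssim\frac{\Ra^{1/2}}{\log^2\Ra},
\]
uniformly in the Prandtl number.
\end{cor}

\begin{proof}
The standard energy balance \cite{DC} reads $\av{|\nabla\bu|^2}=\Ra\,(\Nus-1)$. Apply Theorem \ref{thm:layer} with $\Pe^2=\Ra\,\Nus\ge\Ra$ to get $\Nus\lesssim(\Ra\,\Nus)^{1/3}/\log^{4/3}\Ra$, and rearrange.
\end{proof}

\section{Sharp bounds on energy-constrained cooling}\label{sec:energy}

We return to the disc and constrain the kinetic energy. Here time dependence does not change the rate. For the lower bound we adapt the idea of Section \ref{sec:lower}, with the temperature in place of the stream function. The upper bound appears for smoother sources as \cite[Proposition 5.1]{Tobasco}. We prove it for general $f$, using rolls with the scales of \cite{DT}.

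\begin{thm}\label{thm:energy}
Let $\av{f^2}<\infty$ and $\av f>0$. There is a constant $C(f)>0$ such that, for all sufficiently large $\Pe$,
\[
\frac{C(f)}\Pe\le\inf_{\substack{\bu(\bx,t)\\ \av{|\bu|^2}=\Pe^2}}\av{|\nabla T|^2}\le\inf_{\substack{\bu(\bx)\\ \av{|\bu|^2}=\Pe^2}}\av{|\nabla T|^2}\lesssim\frac{\av{f^2}}\Pe .
\]
\end{thm}

\begin{proof}
For the lower bound, let $\varphi=\min\{1,d/h_0\}$ with $h_0$ as in \eqref{eq:source}. Given $s>0$, let $\gamma(T)=\min\{1,|T|/s\}$ and $\beta(T)=\int_0^T(1-\gamma)$, so that $|\beta|\le s$. Test \eqref{eq:pde} with
\[
\xi=\varphi+(1-\varphi)\gamma(T)=1-(1-\varphi)\beta'(T).
\]
The time derivative contributes $\frac d{dt}\int_D[T-(1-\varphi)\beta(T)]$, which averages to zero. Since $T$ and $\beta(T)$ belong to $H^1_0(D)$, the advective and diffusive terms satisfy
\[
\int_D\xi\,\bu\cdot\nabla T=-\int_D\beta(T)\,\bu\cdot\nabla\varphi\le\frac s{h_0}\int_D|\bu|
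\qquad\text{and}\qquad
\nabla T\cdot\nabla\xi\le\frac{|\nabla T|}{h_0}+\frac{|\nabla T|^2}s .
\]
As $\varphi\le\xi\le1$, the bound \eqref{eq:source} applies and gives
\[
\frac12\av f\le\frac1{h_0}\av{|\nabla T|^2}^{1/2}+\frac1s\av{|\nabla T|^2}+\frac s{h_0}\av{|\bu|}.
\]
Minimizing over $s$, we find $\av{|\nabla T|^2}\gtrsim h_0^2\av f^2/(1+\av{|\bu|})$. This proves the lower bound, because $\av{|\bu|}\le\Pe$.

For the upper bound, take an integer $n\ge4$, and let $U=n^2$ and $\mu\ge1$. Use the flow \eqref{eq:rolls} with a single term of frequency $n$. Choose its cutoff $\chi\in C_c^\infty(1/n,1)$ with $0\le\chi\le1$, equal to one on $[2/n,1-1/U]$, and with $|\chi'|\lesssim1/r+U\one_{\mathcal B}$, where $\mathcal B=\{d<1/U\}$. Then $|\bu|\lesssim\mu U(1+n\one_{\mathcal B})$, so $\|\bu\|\lesssim\mu U$.

Let $f$ be steady with $\|f\|=1$. The identity \eqref{eq:identity} and the bounds on its first three terms are unchanged. Hardy's inequality in the variable $r^2$ gives $\|G/r^2\|\lesssim1$, and hence
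\[
\|\nabla\eta\|^2\lesssim U^{-2}\big(1+n^2\|G/r^2\|^2+U\big)\lesssim1/U .
\]
The function $Z$ now has frequencies of size at most $3n$, and $\|Z\|_\theta\lesssim n^{-1}(\|f_0\|_\theta+1+U\one_{\mathcal B})$. Thus $\|Z\|_{L^2(D\setminus\mathcal B)}\lesssim U^{-1/2}$. On $\mathcal B$ we integrate by parts in $\theta$ and use Poincar\'e's inequality:
\[
\Big|\int_{\mathcal B}Z\,\frac{\partial_\theta T}r\Big|\lesssim n\|Z\|_{L^2(\mathcal B)}\|T\|_{L^2(\mathcal B)}\lesssim U^{1/2}\cdot U^{-1}\|\nabla T\| .
\]
Altogether $\|\nabla T\|^2\lesssim1/U$. Finally, choose $n\sim\Pe^{1/2}$ and $\mu\ge1$ so that $\av{|\bu|^2}=\Pe^2$, and apply Lemma \ref{lem:positive}.
\end{proof}

\end{document}
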